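# Explicit normed spaces at nearly maximal Banach–Mazur distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time, pairs of $n$-dimensional normed spaces whose Banach–Mazur distance is $n^{1-o(1)}$. Over the complex field the second space can be taken to be the conjugate of the first.

The Banach–Mazur distance $d_{BM}(X,Y)$ between two $n$-dimensional normed spaces is the least value of $\|T\|\|T^{-1}\|$ over all isomorphisms $T:X\to Y$. By John's theorem it is at most $n$. Gluskin [6] showed that the order $n$ is attained, and Szarek [14] showed that it is attained by a complex space and its conjugate; see also Bourgain [3]. These spaces are random. It is an old question whether explicit spaces can be at a distance of larger order than $d_{BM}(\ell_1^n,\ell_2^n)=\sqrt n$, and to our knowledge no such example has been given. We refer to [10] and [15] for background on random spaces and derandomization.

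In this note we obtain explicit pairs, real or complex, at distance at least $n^{1-C/\log\log n}$. Thus the exponent is the best possible, although we do not reach the order $n$. By *explicit* we mean that a deterministic algorithm writes the spaces down in time polynomial in $n$. Probability is used only to show that a certain search among sign matrices with $O(\log n)$ entries succeeds.

We distinguish the spaces by the idea of Kalton [9]. His space $Z_2(\alpha)$ is built from two-dimensional pieces, in which vectors of logarithmic size $t$ single out the line of slope $t^{1+i\alpha}$. An isomorphism is reduced to a $2\times2$ matrix, and no such matrix can match two different families of slopes. (A related use of two-dimensional pieces appears in [1].) The finite sections of $Z_2(\alpha)$ are within a power of $\log n$ of Euclidean space, so the obstruction has to be amplified. We keep four slopes, mark them by four sign matrices, and repeat this configuration at every vertex of an expander.

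The last step is the construction of Tanner [17] and Sipser and Spielman [13]. It was used to obtain Euclidean sections of $\ell_1^N$ in [7] and [8], and we follow those papers in shrinking an exceptional set repeatedly, at the cost of a constant factor each time. Our argument takes place on the product of two graphs, and has a counterpart over finite fields in [5] and [12].

We write $|x|$ for the Euclidean norm, and $\|\cdot\|_2$ and $\|\cdot\|_{op}$ for the Hilbert–Schmidt and Euclidean operator norms. Let $d$ be a power of $2$ exceeding a suitable absolute constant, and put
$$\delta=2^{-10},\qquad m=\delta^2d,\qquad k=d^{3/4},\qquad [d]=\{1,\dots,d\}.$$
A vector indexed by $[d]$ is *sparse* if it has at most $d^{7/8}$ nonzero entries. We may assume that $4k\le d^{7/8}$.

**Lemma 1.** *There are $d\times m$ matrices $G_1,\dots,G_4$ with entries $\pm d^{-1/2}$ which have the following properties.*

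*(a) The upper and lower halves of $G=[G_1\ G_2\ G_3\ G_4]$ have all their singular values in $[\frac12,1]$.*

*(b) $\frac12\delta|x|\le|G_j^Tx|\le2\delta|x|$ for all sparse $x\in\mathbf C^d$.*

*(c) $\|G_l^TFG_j\|_2\le14\delta^2\|F\|_2$ whenever $l\ne j$ and $F$ is a $d\times d$ matrix with sparse rows, sparse columns and at most $d^{5/4}$ nonzero entries.*

*Such matrices can be found in time $2^{O(d^2)}$.*

*Proof.* It suffices to consider real $x$ and $F$. Choose the signs independently. By Lemma 5.1 of [2], a random $p\times q$ sign matrix with $q<p$ has its singular values in $[\frac34\sqrt p,\frac54\sqrt p]$, except with probability at most $2\cdot48^qe^{-p/300}$. Hence (a), and by a union bound over supports also (b), hold with probability tending to one as $d\to\infty$. Note that (a) gives $\|G\|_{op}\le\sqrt2$.

Let $\mathcal F$ be the set of matrices as in (c) with $\|F\|_2\le1$ and $\|F\|_{op}\le d^{-1/4}$. Fix $F\in\mathcal F$, and condition on a matrix $G_j$ satisfying (b) and $\|G_j\|_{op}\le\sqrt2$. Then
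$$\mathbf E\|G_l^TFG_j\|_2^2=\delta^2\|FG_j\|_2^2\le4\delta^4,$$
so the median of $\|G_l^TFG_j\|_2$ is at most $3\delta^2$. Talagrand's inequality [16] says that the norm of a Rademacher sum exceeds its median by $t$ with probability at most $4e^{-t^2/8\sigma^2}$, where $\sigma$ is its Lipschitz constant in the signs. Here $\sigma\le\sqrt2d^{-3/4}$. Thus $\|G_l^TFG_j\|_2>4\delta^2$ with probability at most $4\exp(-\delta^4d^{3/2}/16)$. The set $\mathcal F$ has a $\delta^2$-net, for $\|\cdot\|_2$, of cardinality $\exp(O(d^{5/4}\log d))$. We can therefore arrange (a), (b) and $\|G_l^TFG_j\|_2\le6\delta^2$ for all $F\in\mathcal F$ and $l\neq j$.

Now let $F$ be as in (c), with $\|F\|_2=1$. The moduli of its entries sum to at most $d^{5/8}$. So at most $d^{7/8}$ rows and at most $d^{7/8}$ columns have $\ell_1$-norm greater than $d^{-1/4}$. The part of $F$ in these rows contributes at most $4\delta^2$, by two applications of (b). The same holds for the remaining part in these columns. What is left belongs to $\mathcal F$ by Schur's test. This proves (c).

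For each choice of signs and each support, the conditions say that certain rational quadratic forms are positive semidefinite. An exhaustive search therefore takes time $2^{O(d^2)}$. ∎

For real $\alpha$ define the slopes
$$z_1(\alpha)=1,\quad z_2(\alpha)=2,\quad z_3(\alpha)=3,\quad z_4(\alpha)=i\alpha,$$
and let $u_j(\alpha)\in\mathbf C^2$ be the normalization of $(1,z_j(\alpha))$. Define $H^\alpha:\mathbf C^{4m}\to(\mathbf C^2)^d$ by
$$H^\alpha(r_1,\dots,r_4)=\sum_{j=1}^4G_jr_j\otimes u_j(\alpha).$$
We regard $H^\alpha$ as having $d$ rows $H^\alpha_s$, each a $2\times4m$ block. It is the composition of an isometry with $G\otimes1$. So its norm is at most $\sqrt2$, and each of its halves has norm at most $1$.

By (b), any $2k$ rows of $G$ form a matrix of norm at most $4\delta$. Hence each half of $G$ or of $H^\alpha$ remains bounded below by $\frac14$ when at most $2k$ rows are deleted. Also, since $u_1$ and $u_2$ are independent, (b) gives an absolute constant $c>0$ such that
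$$\Big\|\sum_sx_sH^\alpha_s\Big\|_2^2\ge c\sum_s\|x_s\|_2^2\tag1$$
for every sparse sequence $(x_s)$ of $2\times2$ matrices.

Let $M\ge2d$ be even. By [11] and [4], one can construct in deterministic polynomial time a bipartite multigraph $(V,E)$ on $M$ vertices which is a union of $d$ perfect matchings and is Ramanujan. Its adjacency matrix is then $A=A_0+A_1$, where $\|A_1\|_{op}\le2\sqrt d$, and $A_0(a,b)$ is $2d/M$ for $a,b$ on opposite sides and zero otherwise. In particular
$$\langle A1_Z,1_Z\rangle\le3\sqrt d\,|Z|\qquad\text{if }Z\subset V,\ |Z|\le2M/d.\tag2$$

The *colour* $s(e)\in[d]$ of an edge is the number of its matching. We write $sa$ for the vertex joined to $a$ by the edge of colour $s$. Direct the edges of the first $d/2$ colours from one side to the other, and the remaining edges in the opposite way. Put $w(a,e)=1$ if $a$ is the tail of $e$, and $w(a,e)=\frac18$ if it is the head. Define $\partial_\alpha:(\mathbf C^{4m})^V\to(\mathbf C^2)^E$ by
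$$(\partial_\alpha r)(e)=\sum_{a\in e}w(a,e)H^\alpha_{s(e)}r(a).$$

Suppose that each vertex of $Z\subset V$ is joined to $V\setminus Z$ by at most $2k$ edges, and let $E(Z)$ be the set of edges with both ends in $Z$. Then
$$|1_{E(Z)}\partial_\alpha r|\ge\tfrac18|1_Zr|.\tag3$$
Indeed, the tails contribute a vector of norm at least $\frac14|1_Zr|$, and the heads a vector of norm at most $\frac18|1_Zr|$. In particular $\partial_\alpha$ is injective.

Identify $(\mathbf C^2)^E$ with $\mathbf C^N$, where $N=Md$. Our space is
$$X(\alpha)=\ell_1^N/\operatorname{ran}\partial_\alpha .$$
It has dimension $M(d-4m)$. Let $q_\alpha$ be the quotient map. We also give $X(\alpha)$ the Euclidean norm of $\ell_2^N/\operatorname{ran}\partial_\alpha$. The symbol $\|T\|$ always refers to the quotient $\ell_1$-norms. Since $\overline{\partial_\alpha}=\partial_{-\alpha}$, conjugation of coordinates gives the following.

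**Proposition 2.** *The complex conjugate of $X(\alpha)$ is isometric to $X(-\alpha)$, by a map which also preserves the Euclidean norms.*

**Theorem 3.** *Let $\alpha\ne\beta$. There is a constant $K$, depending only on $\alpha$ and $\beta$, such that every operator $T:X(\alpha)\to X(\beta)$ can be written as $T_1+T_2$ with*
$$\operatorname{rank}T_1\le128M/d,\qquad\|T_2\|_2\le d^3M^{K/\log d}\|T\|.$$

*Proof.* Throughout, $C$ denotes a constant depending only on $\alpha$ and $\beta$.

We begin with an estimate at a single pair of vertices; this is the only place where $\alpha\ne\beta$ is used. Let $I,J\subset[d]$ have at most $2k$ elements each, and let $P$ be the coordinate projection annihilating the rows in $I$. Let $R$ be a $d\times d$ array of $2\times2$ blocks with $PR=R$. Write $R=R_J+R_0$, where $R_J$ is the part in the columns $J$. Suppose that $R_0$ has at most $2k$ nonzero blocks in each row and column, and at most $d^{5/4}$ altogether. We claim that for every $4m\times4m$ matrix $B$ there is a row $g=(g(t))_{t\in[d]}$ of $4m\times2$ blocks, supported on $J$, such that
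$$\|B-gH^\alpha\|_2\le C\|\Delta\|_2,\qquad\text{where }\Delta=PH^\beta B-RH^\alpha.\tag4$$

Fix $j$. Let $\phi_j$ be a norm-one functional on $\mathbf C^2$ vanishing at $u_j(\beta)$, and consider the scalar matrix
$$F_j(s,t)=\phi_jR_0(s,t)u_j(\alpha).$$
Let $Q$ be the orthogonal projection of $\mathbf C^m$ onto $\{r:G_jr=0\text{ on }J\}$, and set $Y=F_jG_jQ$. A row $x$ of $F_j$ vanishes on $J$, and $|xG_jQ|$ is the minimum of $|(x+y)G_j|$ over rows $y$ supported on $J$. As $x+y$ is sparse, (b) gives
$$\|Y\|_2\ge\tfrac12\delta\|F_j\|_2.$$

Next restrict $\Delta$ to the $j$-th summand of $\mathbf C^{4m}$, multiply by $Q$ on the right, and apply $\phi_j$ in each row. The term $R_J$ disappears, and so does the $j$-th term of $H^\beta$. Thus $Y$ is within $\|\Delta\|_2$ of a matrix whose range lies in that of $P\hat G$, where $\hat G=[G_l]_{l\ne j}$. Since $P\hat G$ is bounded below by $\frac14$, the orthogonal projection $\Pi$ onto its range satisfies $|\Pi y|\le4|\hat G^TPy|$. As $PY=Y$, we obtain from (c)
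$$\|Y\|_2\le\|\Delta\|_2+4\sum_{l\ne j}\|G_l^TF_jG_j\|_2\le\|\Delta\|_2+168\delta^2\|F_j\|_2.$$
Since $168\delta<\frac14$, it follows that $\|F_j\|_2\le4\delta^{-1}\|\Delta\|_2$ for each $j$.

We now compare slopes. If $R_0(s,t)=\begin{pmatrix}\lambda&\omega\\ \mu&\nu\end{pmatrix}$, then, up to a fixed nonzero factor, $F_j(s,t)$ is
$$\mu+\nu z_j(\alpha)-\lambda z_j(\beta)-\omega z_j(\alpha)z_j(\beta).$$
If this vanishes for $j=1,2,3$, then $\omega=\mu=0$ and $\nu=\lambda$. If it also vanishes for $j=4$, then $\lambda(\alpha-\beta)=0$. So these four functionals on the $2\times2$ matrices are independent, and $\|R_0\|_2\le C\|\Delta\|_2$. Let $\Lambda$ be a left inverse of $PH^\beta$ of norm at most $4$, and put $g=\Lambda R_J$. Then $B-gH^\alpha=\Lambda(\Delta+R_0H^\alpha)$, which proves (4).

We turn to the graph. Call an $E\times E$ array $S$ of $2\times2$ blocks a *lifting* if $q_\beta S=Tq_\alpha$. In that case $S\partial_\alpha=\partial_\beta L$ for a $V\times V$ array $L$ of $4m\times4m$ blocks. That is, for $e\in E$ and $v\in V$,
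$$\sum_{a\in e}w(a,e)H^\beta_{s(e)}L(a,v)=\sum_{f\ni v}w(v,f)S(e,f)H^\alpha_{s(f)}.\tag5$$

The *row*, *column* and *diagonal neighbours* of $(a,v)\in V^2$ are, respectively, the pairs $(a,tv)$, $(sa,v)$ and $(sa,tv)$, where $s,t\in[d]$. They are counted with multiplicity. Given $\Omega\subset V^2$, put
$$I_{av}=\{s:(sa,v)\in\Omega\},\qquad J_{av}=\{t:(a,tv)\in\Omega\}.$$
We say that $\Omega$ is *closed* if $|I_{av}|,|J_{av}|\le2k$ whenever $(a,v)\notin\Omega$. A pair $(a,v)\in\Omega$ is *removable* if $|I_{av}|,|J_{av}|\le2k$ and there are at most $d^{5/4}$ choices of $s\notin I_{av}$, $t\notin J_{av}$ with $(sa,tv)\in\Omega$.

Let $\Omega^*$ be the set of $(e,f)\in E^2$ such that for each end $v$ of $f$ there is an end $a$ of $e$ with $(a,v)\in\Omega$. Let $\epsilon(S,\Omega)$ be the Hilbert–Schmidt norm of the part of $S$ outside $\Omega^*$.

Suppose that $\Omega$ is closed, and that $\Theta$ is a set of removable pairs whose second coordinates all lie on one side of the graph. Then $\Omega'=\Omega\setminus\Theta$ is closed. Our second claim is that for every lifting $S$ there is a lifting $S'$ with
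$$\epsilon(S',\Omega')\le C\epsilon(S,\Omega).\tag6$$

Write $\epsilon=\epsilon(S,\Omega)$. For fixed $v$, the set $Z=\{a:(a,v)\notin\Omega\}$ satisfies the hypothesis of (3). If $e\in E(Z)$ and $f\ni v$, then $(e,f)\notin\Omega^*$. Applying (3) to (5) and summing over $v$, we get
$$\sum_{(a,v)\notin\Omega}\|L(a,v)\|_2^2\le C\epsilon^2.\tag7$$

Fix $(a,v)\in\Theta$, and put $I=I_{av}$ and $J=J_{av}$. Let $e$ be the edge of colour $s$ at $a$, and $f$ the edge of colour $t$ at $v$. Define
$$R(s,t)=\frac{w(v,f)}{w(a,e)}S(e,f)\quad\text{if }s\notin I\text{ and }(e,f)\in\Omega^*,$$
and $R(s,t)=0$ otherwise. If $R(s,t)\ne0$ and $t\notin J$, then $(sa,tv)\in\Omega$. This pair is a row neighbour of $(sa,v)\notin\Omega$ and a column neighbour of $(a,tv)\notin\Omega$. As $\Omega$ is closed and $(a,v)$ is removable, $R$ satisfies the hypotheses of (4).

Take $B=L(a,v)$, and denote the resulting $\Delta$ and $g$ by $\Delta_{av}$ and $g_{av}$. By (5), the row $s\notin I$ of $\Delta_{av}$ is
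$$\frac1{w(a,e)}\Big(\sum_{f\ni v,\ (e,f)\notin\Omega^*}w(v,f)S(e,f)H^\alpha_{s(f)}-w(sa,e)H^\beta_sL(sa,v)\Big).$$
We sum the squared norms over $s$ and over $(a,v)\in\Theta$. For the first term we use $\|H^\alpha\|_{op}\le\sqrt2$ and the fact that each $(e,f)$ occurs at most four times. For the second we note that $(sa,v)\notin\Omega$, that $(a,s)\mapsto(sa,s)$ is injective, and that
$$\sum_s\|H^\beta_sB'\|_2^2\le2\|B'\|_2^2\tag8$$
for every $B'$. Thus (4) and (7) give
$$\sum_{(a,v)\in\Theta}\|L(a,v)-g_{av}H^\alpha\|_2^2\le C\sum_{(a,v)\in\Theta}\|\Delta_{av}\|_2^2\le C\epsilon^2.\tag9$$

Define a $V\times E$ array $h$ by $h(a,f)=g_{av}(s(f))/w(v,f)$ if $v\in f$ and $(a,v)\in\Theta$, and by zero otherwise. This is unambiguous, since $f$ has only one end on the chosen side. Put
$$S'=S-\partial_\beta h,\qquad L'=L-h\partial_\alpha.$$
Then $S'$ is a lifting, and $S',L'$ satisfy (5). Since $g_{av}$ is supported on $J_{av}$, we can have $h(a,f)\ne0$ only if $(a,v)\in\Omega$ for both ends $v$ of $f$. Hence $S'=S$ outside $\Omega^*$ and $L'=L$ outside $\Omega$. On $\Theta$ we have $L'(a,v)=L(a,v)-g_{av}H^\alpha$. By (7) and (9),
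$$\sum_{(a,v)\notin\Omega'}\|L'(a,v)\|_2^2\le C\epsilon^2.\tag{10}$$

Call $(e,v)$ *free* if $(a,v)\notin\Omega'$ for both ends $a$ of $e$. Each of these two pairs then has at most $2k$ row neighbours in $\Omega$. So at most $4k$ edges $f\ni v$ satisfy $(e,f)\in\Omega^*$. We apply (1) to the corresponding terms of (5), written for $S'$ and $L'$, and find that
$$\sum_{f\ni v}\|S'(e,f)\|_2^2\le C\sum_{a\in e}\|H^\beta_{s(e)}L'(a,v)\|_2^2+C\sum_{f\ni v,\ (e,f)\notin\Omega^*}\|S(e,f)\|_2^2.$$
By (8) and (10), the sum of the right-hand side over all free $(e,v)$ is at most $C\epsilon^2$. If $(e,f)\notin(\Omega')^*$, then $(e,v)$ is free for some end $v$ of $f$. This proves (6).

We next find a closed set from which to start. Assume that $\|T\|=1$, and choose a lifting $S$ whose $N$ scalar columns have $\ell_1$-norm at most $1$. Then $\sum\|S(e,f)\|_2\le Md$. Hence at most $M^2/d^3$ blocks have norm greater than $d^4/M$, and the squared norms of the others sum to at most $d^5$. Let $\Omega_0$ consist of all $(a,v)$ with $a\in e$ and $v\in f$ for one of the large blocks $(e,f)$. Then
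$$|\Omega_0|\le4M^2/d^3,\qquad\epsilon(S,\Omega_0)\le d^3.$$

We enlarge this set one point at a time. A *line* is a row or a column of $V^2$, and it is *crowded* if it contains more than $M/d$ points of the current set. Suppose that some pair outside the set lies on no crowded line, and has more than $k$ row neighbours or more than $k$ column neighbours in the set. We then add it, and charge it to a line in which it has more than $k$ such neighbours. Let $\Omega_1$ be the set at which this process stops.

Just after the last charge to a given line, that line contains $p\le2M/d$ points. By (2) they span at most $\frac32\sqrt d\,p$ edges, while each point charged to the line brought more than $k$ new edges. So at most $\frac32d^{-1/4}p$ points were charged to it. Summing over the lines gives $|\Omega_1|-|\Omega_0|\le3d^{-1/4}|\Omega_1|$, and therefore $|\Omega_1|\le8M^2/d^3$.

It follows that the set $W_0$ of vertices which index a crowded line has at most $16M/d^2$ elements. Adjoin to it, one at a time, any vertex having more than $k$ edges into the current set. By (2) the size of the set cannot double. We arrive at a set $W$ with $|W|\le32M/d^2$, such that each vertex of $U=V\setminus W$ has at most $k$ edges into $W$.

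For $D\subset U^2$ write $\Omega(D)=D\cup(V^2\setminus U^2)$, and let $D_0=\Omega_1\cap U^2$. Then $\Omega(D_0)$ is closed and $\epsilon(S,\Omega(D_0))\le d^3$. Moreover each line contains at most $M/d$ points of $D_0$.

It remains to remove $D_0$ in few steps. Let $D\subset D_0$ be nonempty, with $\Omega(D)$ closed. By (2), a point of $D$ has on average at most $3\sqrt d$ row neighbours and at most $3\sqrt d$ column neighbours in $D$. For the diagonal neighbours we use
$$A\otimes A=A_1\otimes A_1+A_0\otimes A+A\otimes A_0-A_0\otimes A_0.$$
The first term has norm at most $4d$. The bound on the lines shows that $(A_0\otimes A)1_D$ and $(A\otimes A_0)1_D$ are at most $2d$ at every point. As $A_0$ has nonnegative entries, we get
$$\langle(A\otimes A)1_D,1_D\rangle\le8d|D|.$$

Consequently, with at most $14d^{-1/4}|D|\le d^{-1/8}|D|$ exceptions, a point of $D$ has at most $k$ row neighbours, $k$ column neighbours and $d^{5/4}$ diagonal neighbours in $D$. Such a point $(a,v)$ is removable from $\Omega(D')$ for every $D'\subset D$ containing it. Indeed, $W$ adds at most $k$ elements to each of $I_{av}$ and $J_{av}$, and $(sa,tv)\in U^2$ whenever $s\notin I_{av}$ and $t\notin J_{av}$. Two applications of (6), one for each side of the graph, remove all these points.

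Since $|D_0|\le M^2$, after at most $17\log M/\log d$ such rounds nothing is left. We then have a lifting $S$ with
$$\epsilon(S,\Omega(\emptyset))\le d^3M^{K/\log d}.$$
If $(e,f)\in\Omega(\emptyset)^*$, then $e$ or $f$ has an end in $W$. So the part of $S$ in $\Omega(\emptyset)^*$ has rank at most $4d|W|\le128M/d$. The quotient maps are coisometries for the Euclidean norms, so $T=q_\beta Sq_\alpha^*$, and the two parts of $S$ give $T_1$ and $T_2$. ∎

**Corollary 4.** *There is a deterministic algorithm which, given $n$, produces in time polynomial in $n$ two integer matrices $\Phi_n,\Psi_n$ with $N\le2n$ rows and the following property. The complex spaces*
$$X_n(\alpha)=\ell_1^N/\operatorname{ran}(\Phi_n+i\alpha\Psi_n),\qquad\alpha\in\mathbf R,$$
*have dimension $n$, and if $\alpha\ne\beta$ then, for all large $n$,*
$$d_{BM}(X_n(\alpha),X_n(\beta))\ge n^{1-C/\log\log n},$$
*where $C$ depends only on $\alpha$ and $\beta$. In particular, $X_n(1)$ is at distance $n^{1-o(1)}$ from its complex conjugate.*

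*Proof.* We may suppose that $n$ is large. Let $d$ be the largest power of $2$ not exceeding $\sqrt{\log n}$, so that the search in Lemma 1 takes polynomial time. Let $M$ be the largest even integer with $M(d-4m)\le n$. Put $X_n(\alpha)=X(\alpha)\oplus_1\ell_1^p$, where $p=n-M(d-4m)<2d$. Rescaling the columns of $\partial_\alpha$ and appending $p$ zero rows gives a matrix $\Phi_n+i\alpha\Psi_n$ of the required form.

Let $T:X_n(\alpha)\to X_n(\beta)$ be an isomorphism. Apply Theorem 3 to its compression to the first summands, which differs from $T$ by an operator of rank at most $4d$. We get $T=T_1+T_2$ with
$$\operatorname{rank}T_1=o(n),\qquad\|T_2\|_2\le\kappa\|T\|,\qquad\kappa=n^{O(1/\log\log n)}.$$
At most $n/4$ singular values of $T_2$ exceed $2\kappa n^{-1/2}\|T\|$. Hence
$$|Tx|\le2\kappa n^{-1/2}\|T\||x|$$
on a subspace of dimension greater than $n/2$. The same holds for $T^{-1}$. We can therefore choose $x\ne0$ so that the first estimate applies to $x$ and the second to $Tx$. This gives $\|T\|\|T^{-1}\|\ge n/(4\kappa^2)$. The last assertion follows from Proposition 2. ∎

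**Corollary 5.** *There is a deterministic polynomial time construction of two centrally symmetric polytopes in $\mathbf R^n$, each with at most $4n$ vertices, whose Banach–Mazur distance is at least $n^{1-C/\log\log n}$ for all large $n$. Here $C$ is an absolute constant.*

*Proof.* A real-linear operator $T:X(0)\to X(1)$ is the sum of the linear map $\frac12(Tx-iT(ix))$ and the conjugate-linear map $\frac12(Tx+iT(ix))$. Both have norm at most $\|T\|$, and by Proposition 2 we can apply Theorem 3 to both. The proof of Corollary 4 now gives the stated bound for the real spaces underlying $X_{\lfloor n/2\rfloor}(0)$ and $X_{\lfloor n/2\rfloor}(1)$, with a one-dimensional $\ell_1$-summand added when $n$ is odd.

Finally, replace the unit ball of the complex space $\ell_1^N$ by the convex hull of the vectors $\pm e_j,\pm ie_j$, where $(e_j)$ is the unit vector basis. This changes each quotient norm by a factor of at most $\sqrt2$. The new unit balls are polytopes with at most $4n$ vertices, and Gaussian elimination provides rational coordinates for them. ∎
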